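\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\ls}{\lesssim}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\title[Hydrostatic approximation beyond Gevrey class $3/2$]
{Sobolev stability and Gevrey instability of hydrostatic approximation for the Navier-Stokes equations in a thin domain}
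\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hydrostatic approximation of the 2-D Navier-Stokes equations between two no-slip walls, where the best known results need convex data of Gevrey class $\frac32$. We prove that the hydrostatic Navier-Stokes/Prandtl system is locally well-posed in Sobolev spaces, under a spectral condition which all convex data satisfy. For data symmetric about the middle of the strip, under a similar condition, we justify the hydrostatic limit in Sobolev regularity with the rate $\e^2$. Without symmetry the index $\frac32$ is sharp for this limit: for flows with constant flux, we construct a convex datum, lying in every Gevrey class of index larger than $\frac32$, for which the rate fails.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem and related results}
Let an incompressible fluid of viscosity $\e^2$ fill the strip $\T\times(0,\e)$ and adhere to its walls. If its velocity is written as $(u^\e,\e v^\e)(t,x,y/\e)$, the Navier-Stokes equations become the following system in $\cS=\T\times(0,1)$, with $\Delta_\e=\e^2\pa_x^2+\pa_y^2$:
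\begin{equation}\label{ANS}
\left\{\begin{aligned}
&\pa_tu^\e+u^\e\pa_xu^\e+v^\e\pa_yu^\e-\Delta_\e u^\e+\pa_xp^\e=0,\\
&\e^2(\pa_tv^\e+u^\e\pa_xv^\e+v^\e\pa_yv^\e-\Delta_\e v^\e)+\pa_yp^\e=0,\\
&\pa_xu^\e+\pa_yv^\e=0,\quad (u^\e,v^\e)|_{y=0,1}=0,\quad (u^\e,v^\e)|_{t=0}=(u_0,v_0).
\end{aligned}\right.
\end{equation}
Its formal limit is the hydrostatic Navier-Stokes/Prandtl system
\begin{equation}\label{HNS}
\left\{\begin{aligned}
&\pa_tu_p+u_p\pa_xu_p+v_p\pa_yu_p-\pa_y^2u_p+\pa_xp_p=0,\qquad \pa_yp_p=0,\\
&\pa_xu_p+\pa_yv_p=0,\quad (u_p,v_p)|_{y=0,1}=0,\quad u_p|_{t=0}=u_0.
\end{aligned}\right.
\end{equation}
The pressure gradient is periodic in $x$, and its mean must be determined. We allow either of the usual choices, the same for both systems:
\begin{itemize}
\item[(G)] the mean of $\pa_xp$ is a given constant $G$ (the pressure is periodic when $G=0$);
\item[(Q)] the flux $\int_0^1u\,dy$ is constant in time.
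\end{itemize}

The term $v_p\pa_yu_p$ loses a tangential derivative. Without viscosity, convexity in $y$ compensates for this loss, and both well-posedness and the hydrostatic limit hold in finite regularity \cite{Br,Gr,MW}. Renardy \cite{Ren} showed that some profiles with inflection points produce growth like $e^{c|k|t}$. For the viscous problem, Paicu, Zhang and Zhang \cite{PZZ} treated small analytic data. G\'erard-Varet, Masmoudi and Vicol \cite{GMV} solved \eqref{HNS} for convex data of Gevrey class $\frac98$, and the limit in that class was justified in \cite{WWZ}. The authors of \cite{GMV} asked whether \eqref{HNS} is well-posed in Sobolev spaces. By analogy with Tollmien-Schlichting waves, they conjectured that the best possible Gevrey index is $\frac32$. This index was reached by G\'erard-Varet, Iyer and Maekawa \cite{GIM} for the linearization at a shear flow, and by C.~Wang and Y.~Wang \cite{WW}, whose main theorem is the estimate
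\begin{equation}\label{rate}
\sup_{0\le t\le T}\|(u^\e-u_p,\e v^\e-\e v_p)\|_{L^2\cap L^\infty}\le C\e^2
\end{equation}
for strictly convex data of Gevrey class $\frac32$. We know of no result for \eqref{HNS} or \eqref{rate} in lower regularity.

On the spectral side, the Tollmien-Schlichting waves of symmetric channel flows \cite{Lin} were constructed by Grenier, Guo and Nguyen \cite{GGN}. Li, Wang and Zhang \cite{LWZ} determined the neutral curves of Poiseuille flow, and noted that modes with odd stream function have no eigenvalue in this regime. Almog and Helffer \cite{AH} proved resolvent bounds outside the unstable band, including zero wave number, for the even modes of symmetric strictly concave shear flows. Theirs is the result closest to our Proposition \ref{pro:OS}.

In this paper we show that the index $\frac32$ is no obstruction for \eqref{HNS}, nor for \eqref{rate} in the symmetric class, but that it is one for \eqref{rate} in general.

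\subsection{Statement of the main results}
Write $H^{r,l}=H^r_x(\T;H^l_y(0,1))$, and let $P_0$ be the mean in $x$. We take $v_0=-\int_0^y\pa_xu_0$ and put $\pi_0=\int_0^1(\pa_y^2u_0-\pa_xu_0^2)dy$. The datum is \emph{compatible} if
\begin{equation}\label{comp}
u_0|_{y=0,1}=0,\quad \pa_x\int_0^1u_0\,dy=0,\quad
\pa_y^2u_0|_{y=0,1}=\begin{cases}\pi_0-P_0\pi_0+G&\text{in case (G)},\\ \pi_0&\text{in case (Q)}.\end{cases}
\end{equation}

We replace convexity by a spectral condition. A real $U\in C^3([0,1])$ with $U(0)=U(1)=0$ is \emph{unimodal} if $U'$ has exactly one zero $a$ in $[0,1]$, and $U''(a)>0$. Its Rayleigh problem is
\begin{equation}\label{Ray}
\psi''-\alpha^2\psi=\frac{U''\psi}{U-c-i0},\qquad \psi\in H^1_0(0,1),\quad \Im c\ge0,\quad c\notin\{0,\min U\}.
\end{equation}
A unimodal $U$ is \emph{stable} if \eqref{Ray} has no nonzero solution with $\alpha=0$. It is \emph{symmetrically stable} if moreover $U$ is even and \eqref{Ray} has no nonzero odd solution with $\alpha>0$. Parity always refers to $y\mapsto1-y$. By Lemma \ref{lem:convex}, \emph{every profile with $U''>0$ in $(0,1)$ is stable, and is symmetrically stable if it is even.} For $\alpha=0$ and $\Im c>0$, problem \eqref{Ray} has a nonzero solution exactly when $\int_0^1(U-c)^{-2}dy=0$, which is the instability criterion of \cite{Ren}. A condition of the same type is used for the quasineutral limit in \cite{HR}.

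\begin{theorem}\label{thm:WP}
Let $N\ge12$ be an integer, let $u_0\in H^{N,4}$ be compatible, and assume that $u_0(x,\cdot)$ is stable for every $x$. Then for some $T>0$ the system \eqref{HNS} has a unique solution
\[
u_p\in C([0,T];H^{N-6,4})\cap C^1([0,T];H^{N-6,2}).
\]
The time $T$ and the norm of the solution are uniform for compatible data in a neighborhood of $u_0$ in $H^{N,4}$. On this neighborhood, $u_p\in L^2(0,T;H^{0,1})$ is a Lipschitz function of the datum.
\end{theorem}

\begin{theorem}\label{thm:limit}
Let $u_0\in H^{12,4}$ be compatible, and assume that $u_0(x,\cdot)$ is symmetrically stable for every $x$. Then there exist $T,C>0$ such that \eqref{rate} holds for all small $\e$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Consider case {\rm(Q)}. There is a smooth compatible datum $u_0$ with $\pa_y^2u_0\ge1$ and
\[
e^{\langle D_x\rangle^\theta}u_0\in H^{12,4}\qquad\text{for every }\theta<\tfrac23,
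\]
and there are sequences $\e_n\to0$ and $t_n\to0$, such that
\[
\|(u^{\e_n}-u_p,\e_nv^{\e_n}-\e_nv_p)(t_n)\|_{L^\infty}\ge\e_n^{4/3}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm:WP} answers the Sobolev question of \cite{GMV}, contrary to the conjecture made there. Theorem \ref{thm:limit} removes the Gevrey hypothesis of \cite{WW} for symmetric data. Theorem \ref{thm:sharp} shows that, for general convex data, \eqref{rate} extends to no larger Gevrey class. We use one more derivative in $y$ than \cite{WW}, and have not optimized the number of derivatives used or lost in $x$. We do not decide whether $u^\e\to u_p$, without a rate, for all convex Sobolev data.
\end{remark}

\begin{remark}
In case {\rm(G)}, \eqref{comp} gives $P_0\pa_y^2u_0|_{y=0}=G$. The compatibility condition in the arXiv versions of \cite{GMV,WW} is that of $G=0$, which is inconsistent with strict convexity up to the wall. We read those results as allowing a mean pressure gradient. Theorems \ref{thm:WP} and \ref{thm:limit} do apply when $G=0$. An example is
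\[
u_0=-\sin\pi y+\eta\big(f_1(y)\cos\vartheta(x)+f_2(y)\sin\vartheta(x)\big),
\]
with $\vartheta\in H^{12}(\T)$, $\eta$ small, and $f_1,f_2\in C_c^\infty(0,1)$ even, orthonormal, and orthogonal to $1$ and $\sin\pi y$.
\end{remark}

\subsection{Sketch of the proof}
\begin{enumerate}
\item {\bf A linear estimate without loss.} The linearized system gains half a tangential derivative on the vorticity. Theorems \ref{thm:WP} and \ref{thm:limit} follow from this in Section 3.

\item {\bf Freezing the coefficients.} At frequency $k$ we localize in $(t,x)$ at scale $k^{-1/2}$. The error has the same size as the gain. It matters only for waves moving at the speed $\min U$, and there a weighted energy estimate absorbs it (Section 4).

\item {\bf The Orr-Sommerfeld equation.} As in \cite{CLWZ,GMM,WW}, we split the vorticity into a part vanishing at the walls and two boundary layers. We then use compactness, in the spirit of the limiting absorption principle of \cite{WZZ} (Section 5). One obstruction remains: the Rayleigh solution $\psi=U$ at $c=\alpha=0$.

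\item {\bf The interaction of the two walls.} Symmetry excludes the mode $\psi=U$. In general this mode obeys a scalar dispersion relation involving both wall slopes. We show in Section 6 that for $\e=0$ it has no unstable root, whatever the slopes.

\item {\bf Instability.} For $\e>0$ the same relation has an unstable root at $k\sim\e^{-6/7}$, with growth rate $k^{2/3}$. We place a sequence of such waves on disjoint intervals, and separate them by an approximate finite speed of propagation (Section 7).
\end{enumerate}

\subsection{Notations}
\noindent - $\|\cdot\|$ is the $L^2$ norm, $\varphi=y(1-y)$, $\na_\e=(\e\pa_x,\pa_y)$ and $f_{\ne}=f-P_0f$.

\noindent - A \emph{velocity} is a field $w=(u,\e v)$ with $\pa_xu+\pa_yv=0$ and $u=v=0$ at the walls. We put $\curl f=\pa_yf_1-\e\pa_xf_2$ and $\om=\curl w$, so that $\|\na_\e w\|=\|\om\|$. Also $\cB(w,W)=(u\pa_x+v\pa_y)W$.

\noindent - Equations for velocities hold modulo a pressure term $(\pa_xp,\e^{-1}\pa_yp)$. If $\e=0$, the second component is replaced by $\pa_yp=0$. In linear equations we impose $P_0\pa_xp=0$ in case (G), and zero flux in case (Q).

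\noindent - $\|w\|_{Y^r}=\|(\om,\varphi\pa_y\om)\|_{H^{r,0}}$, $Z^r=H^{r+1,0}\cap H^{r,1}$, and $\|f\|_{L^2_\ga X}=\|e^{-\ga t}f\|_{L^2(0,T;X)}$.

\noindent - $\psi$ is \emph{clamped} if $\psi=\pa_y\psi=0$ at $y=0,1$. For functions of $y$, $\|\psi\|_1^2=\|\psi'\|^2+\alpha^2\|\psi\|^2$.

\section{Preliminary lemmas}

\begin{lemma}\label{lem:gs}
Let $J$ be a bounded open interval. Let $\Theta\in C^2(\bar J)$ be real, with no zero in $J$ and zeros of order at most two at the endpoints. If $\psi\in H^1_0(J)$ solves $\psi''=(\alpha^2+\Theta''/\Theta)\psi$, then $\psi$ is a multiple of $\Theta$ and $\alpha\psi=0$.
\end{lemma}
\begin{proof}
The identity $\int|\psi'|^2+\frac{\Theta''}\Theta|\psi|^2=\int|\psi'-\frac{\Theta'}\Theta\psi|^2$ holds on $C_c^\infty(J)$, hence on $H^1_0(J)$ by Hardy's inequality. Test the equation with $\bar\psi$.
\end{proof}

\begin{lemma}\label{lem:convex}
If $U\in C^3([0,1])$, $U(0)=U(1)=0$ and $U''>0$ in $(0,1)$, then $U$ is unimodal and \eqref{Ray} has no nonzero solution for any $\alpha\ge0$.
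\end{lemma}
\begin{proof}
The first assertion is clear. For real $c\notin[\min U,0]$, use Lemma \ref{lem:gs} with $\Theta=U-c$. Otherwise test with $\bar\psi$ and take the imaginary part. If $\Im c>0$, this gives $\psi=0$. If $\min U<c<0$, it shows that $\psi$ vanishes at the two roots of $U=c$, so $\psi\in H^2$ by Hardy's inequality. By Lemma \ref{lem:gs}, $\psi$ is zero outside the roots and a multiple of $U-c$ between them. As $\psi'$ is continuous, $\psi=0$.
\end{proof}

Next we record some standard estimates. Suppose that $\e=0$ and $0\le\nu\le1$, or that $\nu=\e^2\le1$. If a velocity solves $(\pa_t-\nu\pa_x^2-\pa_y^2)w=f$, then, uniformly in $\e$ and $\nu$,
\begin{equation}\label{Stokes}
\|\om\|_{L^\infty H^{r,0}}+\|(\pa_tw,\na_\e\om)\|_{L^2H^{r,0}}\ls\|\om(0)\|_{H^{r+1,0}}+\|f\|_{L^2H^{r,0}}.
\end{equation}
This follows by testing with $\pa_tw$ and using the $H^2$ estimate for the steady problem in each Fourier mode.

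Each Fourier mode of a velocity satisfies $\|\hat w\|_{L^\infty_y}\ls\|\hat\om\|$, $\|\hat v\|_{L^\infty_y}\le|k|\|\hat u\|$ and $\|\hat v/\varphi\|_{L^\infty_y}\ls|k|\|\hat\om\|$. Hence
\begin{equation}\label{prod}
\|\cB(w_1,w_2)\|_{H^{r,0}}\ls\|w_1\|_{Z^1}\|w_2\|_{Z^r}+\|w_1\|_{Z^r}\|w_2\|_{Z^1}.
\end{equation}
The curl of $f=\cB(w_1,w_2)+\cB(w_2,w_1)$ is $\cB(w_1,\om_2)+\cB(w_2,\om_1)$. So if $w_1,w_2$ are single modes with frequencies $k_1,k_2$, then
\begin{equation}\label{prod2}
\|(f,\curl f)\|\ls(|k_1|+|k_2|)\|w_1\|_{Y^0}\|w_2\|_{Y^0}.
\end{equation}

Finally, we define
\[
A(z)=\int_0^\infty\Ai\big(e^{-i\pi/6}(z+s)\big)ds,\qquad A_1(z)=\int_0^\infty A(z+s)ds,\qquad h=A''/A.
\]
Then $A'''=-izA'$, and one integration gives
\begin{equation}\label{hid}
ih(z)=z+A_1(z)/A(z).
\end{equation}
We use the following result of Romanov \cite{Rom}. It is stated in \cite[Lemma 8.1]{CLWZ} for the function $A_0(z)=e^{i\pi/6}\overline{A(\bar z)}$.

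\begin{lemma}\label{lem:Rom}
In the half-plane $\Im z\ge0$, $A$ has no zero and $\Re(A'/A)\le-\frac13$.
\end{lemma}

The classical expansion of $\Ai$ gives, as $z\to\infty$ in this half-plane,
\begin{equation}\label{asy}
-A'/A\sim e^{-i\pi/4}z^{1/2},\qquad A_1/A\sim e^{i\pi/4}z^{-1/2},\qquad h\sim-iz.
\end{equation}
In particular $-\Re(A'/A)\asymp|A'/A|\asymp\langle z\rangle^{1/2}$ there. The next lemma is proved in Section 6.

\begin{lemma}\label{lem:Airy}
For $\Im z\ge0$, and $\mu_0,\mu_1$ in a compact subset of $(0,\infty)$,
\[
\big|\mu_0^{5/3}h(\mu_0^{-2/3}z)+\mu_1^{5/3}h(\mu_1^{-2/3}z)\big|\asymp\langle z\rangle.
\]
\end{lemma}

\section{Proof of Theorems \ref{thm:WP} and \ref{thm:limit}}
\subsection{The key a priori estimate}
Given a velocity $W=(U,\e V)$, we consider
\begin{equation}\label{lin}
\cL_Ww:=(\pa_t-\nu\pa_x^2-\pa_y^2)w+\cB(W,w)+\cB(w,W)=f,\qquad w|_{t=0}=0.
\end{equation}
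Let $\cK$ be a compact subset of $C^3([0,1])$. We treat two cases together.

\smallskip
\noindent{\bf Case H:} $\e=0$, $0<\nu\le1$, and the profiles in $\cK$ are stable.

\noindent{\bf Case S:} $0<\nu=\e^2\le1$, the profiles in $\cK$ are symmetrically stable, and $U,u$ are even.

\begin{proposition}\label{pro:key}
Given $\cK$ and $M_0$, there are $\varrho,\ga_0,C>0$, independent of $\e,\nu,T$, with the following property. Assume that on $[0,T]$
\begin{equation}\label{coef}
\|U\|_{H^{6,4}}+\|\pa_tU\|_{H^{6,2}}\le M_0,\qquad \sup_x\dist_{C^3}(U(t,x,\cdot),\cK)\le\varrho.
\end{equation}
Then for $\ga\ge\ga_0$, every solution of \eqref{lin} with $\om\in L^2(0,T;H^1(\cS))$ satisfies
\[
\ga^{1/6}\|w\|_{L^2_\ga Y^0}+\nu^{1/2}\|\pa_x\om\|_{L^2_\ga L^2}\le C\|(\curl f,P_0f_1)\|_{L^2_\ga L^2}.
\]
\end{proposition}

We prove this proposition in Section 4.

\subsection{Proof of Theorem \ref{thm:WP}}
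Put $n=N-2$ and $\cK=\{u_0(x,\cdot):x\in\T\}$, and identify a velocity with its first component. Add $-\nu\pa_x^2u$ to \eqref{HNS}. By \eqref{prod}, the new system is a semilinear parabolic equation in $Z^n$. It has a local solution $u\in CZ^n\cap L^2(H^{n+2,0}\cap H^{n,2})$, which persists while $\|u\|_{Z^1}$ is bounded. Suppose that on $[0,T]$, with $T\le1$,
\begin{equation}\label{boot}
\|u\|_{L^\infty H^{n-1,1}}\le R,\qquad E:=\|u\|_{L^2Y^n}\le1.
\end{equation}
All constants below are independent of $\nu$.

\underline{Time and normal derivatives.} Applying \eqref{Stokes} and \eqref{prod} to $u-u_0$, we get
\begin{equation}\label{lev1}
\|u\|_{L^\infty H^{n-1,1}}+\|\pa_tu\|_{L^2H^{n-1,0}}\le C_1(1+\|u_0\|_{H^{N,4}}+RE).
\end{equation}
Fix $R=2C_1(3+\|u_0\|_{H^{N,4}})$. By \eqref{comp}, $\pa_tu(0)\in H^{n,2}$ vanishes at the walls, and so $\pa_t^2u(0)\in H^{n-2,0}$. We may therefore differentiate the equation twice in time. By \eqref{prod},
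\[
\|\pa_t\cB(u,u)\|_{H^{n-2,0}}\ls\|\pa_tu\|_{Z^{n-2}},\qquad
\|\pa_t^2\cB(u,u)\|_{H^{n-3,0}}\ls\|\pa_t^2u\|_{Z^{n-3}}+\|\pa_tu\|_{Z^{n-3}}^2.
\]
Now \eqref{Stokes}, \eqref{lev1} and Gronwall's inequality bound $\pa_tu$ in $L^\infty H^{n-2,1}$ and $\pa_t^2u$ in $L^2H^{n-2,0}$. The basic energy estimate then bounds $\pa_t^2u$ in $L^\infty H^{n-3,0}\cap L^2H^{n-3,1}$. The steady $H^2$ estimate bounds $u$ in $L^\infty H^{n-2,2}$ and $\pa_tu$ in $L^\infty H^{n-3,2}$. Finally, the identity
\[
\pa_y^2\om=(\pa_t-\nu\pa_x^2+u\pa_x+v\pa_y)\om
\]
and its $y$-derivative bound $u$ in $L^\infty H^{n-3,3}$ and $L^\infty H^{n-4,4}$.

This gives the first condition of \eqref{coef} for $U=u$, with $M_0$ depending only on $R$. By interpolation, $\|u(t)-u_0\|_{L^\infty_xC^3_y}\ls t^{1/4}$. Let $\varrho$ correspond to $\cK$ and $2M_0$. For small $T$, the profiles stay within $\varrho/2$ of $\cK$.

\underline{Tangential derivatives.} For $1\le j\le n$,
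\[
\cL_u\pa_x^j(u-u_0)=-\cL_u\pa_x^ju_0-\sum_{0<i<j}\binom ji\cB(\pa_x^iu,\pa_x^{j-i}u).
\]
For $j=0$ the sum is replaced by $-\cB(u,u)$, plus the constant $G$ in case (G). Since
\[
(|k_1|+|k_2|)|k_1|^i|k_2|^{j-i}\ls|k_1|^j|k_2|+|k_1||k_2|^j\qquad(0<i<j),
\]
\eqref{prod2} bounds each right-hand side and its curl by $C(1+\|u\|_{Y^2}\|u\|_{Y^n})$. Proposition \ref{pro:key} with $\ga=1/T$ gives $E\le CT^{1/6}(1+E)$. With \eqref{lev1}, this improves \eqref{boot} if $T$ is small. So all the above bounds hold on an interval independent of $\nu$, and also for nearby data.

\underline{Conclusion.} As $\nu\to0$, a subsequence converges in $C([0,T];H^{3,3})$ to a solution of \eqref{HNS} with the same bounds. The energy estimates, applied with $\nu=0$, show that $u$, $\pa_tu$, $\pa_t^2u$ are continuous in $H^{n-1,1}$, $H^{n-2,1}$, $H^{n-3,0}$ respectively. The steady estimates then give the stated continuity.

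The difference $w$ of two solutions solves the equation linearized at their average, with $\nu=0$. We apply Proposition \ref{pro:key} to $w-w(0)$, moving $-\nu\pa_x^2w$ into the source, and let $\nu\to0$. This gives the Lipschitz bound. If any solution in the stated class agrees with ours up to a time $t_0<T$, then by continuity the average satisfies \eqref{coef}, with $2M_0$, slightly beyond $t_0$. The same argument shows that they agree there. \qed

\subsection{Proof of Theorem \ref{thm:limit}}
Let $W=(u_p,\e v_p)$ be given by Theorem \ref{thm:WP}, and let $(u^\e,v^\e)$ be the global strong solution of the two-dimensional system \eqref{ANS}. Both $u_p$ and $u^\e$ are even, by uniqueness. After reducing $T$, Proposition \ref{pro:key} applies in Case S. The error $w=(u,\e v)=(u^\e,\e v^\e)-W$ vanishes at $t=0$. Putting the vertical residual into the pressure, we find
\begin{gather*}
\cL_Ww=(\e^2R_p,0)-\cB(w,w),\\
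R_p=\pa_x^2u_p+\pa_x\int_0^y(\pa_t+u_p\pa_x+v_p\pa_y-\Delta_\e)v_p\,dy'.
\end{gather*}
Here $R_p$ is bounded in $L^\infty H^{2,1}$. With all norms taken on $(0,t)$, set
\[
X(t)=\e^2+\|w\|_{L^2Y^2}+\e\|\om\|_{L^2H^{3,0}}.
\]
As long as $\|\om\|_{H^{2,0}}\le1$, \eqref{Stokes} and \eqref{prod} give
\[
\|\om\|_{L^\infty H^{1,0}}+\|\pa_y\om\|_{L^2H^{1,0}}\ls X,\qquad
\|\om\|_{L^\infty H^{2,0}}+\|\pa_tw\|_{L^2H^{2,0}}\ls\e^{-1}X.
\]
Consequently $\|u\|_{L^\infty H^{3,0}}^2\ls\|\pa_tu\|_{L^2H^{2,0}}\|u\|_{L^2H^{4,0}}\ls\e^{-3}X^2$, and
\begin{align*}
\|u\pa_x\om+v\pa_y\om\|_{L^2H^{2,0}}\ls{}&\|\om\|_{L^\infty H^{1,0}}\|\om\|_{L^2H^{3,0}}+\|\om\|_{L^\infty H^{2,0}}\|\varphi\pa_y\om\|_{L^2H^{2,0}}\\
&+\|u\|_{L^\infty H^{3,0}}\|\pa_y\om\|_{L^2H^{1,0}}\ls\e^{-3/2}X^2.
\end{align*}
The mean force $\pa_yP_0(uv)$ obeys the same bound. Apply Proposition \ref{pro:key} to $\pa_x^jw$ for $j\le2$. By \eqref{prod2} the commutators are $O(\|w\|_{Y^2})$, and a fixed large $\ga$ absorbs them. We obtain $X\ls\e^2+\e^{-3/2}X^2$. By continuity, $X\ls\e^2$ on $[0,T]$ for small $\e$. Since $\|w\|_{L^\infty}\ls\|\om\|_{H^{1,0}}$, \eqref{rate} follows. \qed

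\section{The proof of Proposition \ref{pro:key}}

With frozen coefficients, \eqref{lin} reduces to the Orr-Sommerfeld equation
\begin{equation}\label{OS}
(U-c)\om-U''\psi+\frac ik\om''=f=\frac F{ik},\qquad\om=\psi''-\alpha^2\psi,\qquad\Im c\ge\frac{\alpha^2}k,
\end{equation}
for a clamped $\psi\in H^4(0,1)$. Here $k>0$ is real; negative $k$ are treated by conjugation. The following estimates are proved in Section 5.

\begin{proposition}\label{pro:OS}
Fix $\cK$, $M\ge1$ and $0<c_1<\min_{U\in\cK}|\min U|$. There is $C_0$, and for each $\eta>0$ there are $C_\eta,k_0,\varrho>0$, such that the following holds. Let $U$ be real, $U(0)=U(1)=0$, $\dist_{C^3}(U,\cK)\le\varrho$, $k\ge k_0$ and $|c|\le3M$. Let $\alpha=0$ in Case H, and let $U$ be even and $\psi$ odd in Case S. Then \eqref{OS} implies
\begin{gather}
k^{1/2}\|\om\|\le\eta\|F\|+C_\eta\Big(\Big|\int_0^1F\,dy\Big|+\mathbf 1_{|c|\ge c_1}k^{1/4}\|\varphi\om'\|\Big),\label{P1}\\
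\|\psi\|_1\le C_0k^{-2/3}\|F\|,\label{P2}\\
\|\psi\|_1\le C_0k^{-3/4}\|F\|\quad\text{and}\quad\|\psi\|\le\eta k^{-3/4}\|F\|\qquad\text{if }|c|\ge c_1/8.\label{P3}
\end{gather}
\end{proposition}

Extend $U$ to $t\in\R$ by its values at $t=0$ and $t=T$. Let $(\tau,k)$ be dual to $(t,x)$, and put $\Lambda=\ga+i\tau+\nu k^2$, $c=i\Lambda/k$ and $\alpha=\e|k|$. On $\R\times\cS$ define
\[
L\psi=(\Lambda-\pa_y^2)\om+U\pa_x\om-\pa_y^2U\pa_x\psi,\qquad\om=\Delta_\e\psi.
\]
The domain of $L$ consists of the clamped $\psi$, odd in Case S, with $|\Lambda|^{1/2}\om,\ \Lambda\na_\e\psi,\ L\psi\in L^2$. It does not depend on $\ga$. We first show that for large $\ga$
\begin{equation}\label{main}
\||\Lambda|^{1/2}\om\|+\||D_x|^{1/2}\om\|+\ga^{1/6}\|\varphi\pa_y\om\|\ls\|L\psi\|.
\end{equation}

\underline{A weighted energy estimate.} Test $L\psi$ with $\varphi^2\om$, and put $b=\varphi^2\pa_y^2U$. The nonlocal term gives
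\[
-\Re\langle b\pa_x\psi,\Delta_\e\psi\rangle=\Re\langle\pa_yb\,\pa_x\psi,\pa_y\psi\rangle+\frac12\int\pa_xb\,(|\e\pa_x\psi|^2-|\pa_y\psi|^2).
\]
There are no boundary terms, and we obtain
\begin{equation}\label{W}
\|\varphi\pa_y\om\|^2\ls\|L\psi\|\|\om\|+\|\om\|^2+\|\pa_x\psi\|\|\pa_y\psi\|.
\end{equation}

\underline{Frequency decomposition.} Let $\chi\in C_c^\infty(-2,2)$ take values in $[0,1]$ and equal $1$ on $[-1,1]$. Let $\sum_K\beta(k/K)=1$ be a dyadic partition of unity on $k\neq0$. Define the multipliers
\[
P_K=\chi(|c|/M)\beta(k/K),\qquad\tilde P_K=\big(1-\chi(4|c|/c_1)\big)P_K,\qquad P_\infty=1-\sum_KP_K,
\]
and write $\psi_K,\tilde\psi_K,\psi_\infty$ for the corresponding parts of $\psi$. On the support of $P_K$ we have $\ga+|\tau|+\nu K^2\ls K$. After dilation by $K$, the symbols of $P_K$ and $\tilde P_K$ are therefore bounded in $C_c^\infty(\R^2)$.

Let $a$ be bounded and Lipschitz in $(t,x)$, possibly with operator values. The convolution kernel gives $\|[P_K,a]\|\ls K^{-1}$ and, after an integration by parts, $\|[P_K,a]\pa_x\|\ls1$. Splitting $g$ at frequency $K$, we get
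\[
\|[P_K,a]\pa_xg\|\ls K^{-1/2}\||D_x|^{1/2}g\|,
\]
and likewise for $\tilde P_K$. We use this with $a=U$, and with $a=\pa_y^2U$ acting from $H^1_y$ to $L^2_y$. With $R_K=\|L\psi_K\|+\|L\tilde\psi_K\|$, the result is
\begin{equation}\label{sum}
\|L\psi_\infty\|^2+\sum_KR_K^2\ls\|L\psi\|^2+\ga^{-1}\||D_x|^{1/2}\om\|^2.
\end{equation}

\underline{Estimate of $\psi_\infty$.} Let $\|\cdot\|_{-1}$ be the norm dual to $\|\na_\e\cdot\|$. Testing with $\psi$ at each frequency gives
\begin{equation}\label{res}
\|\Lambda\na_\e\psi\|+\||\Lambda|^{1/2}\om\|\ls\|(\Lambda-\pa_y^2)\om\|_{-1},
\end{equation}
while $\|U\pa_x\om-\pa_y^2U\pa_x\psi\|_{-1}\ls\|\pa_x\na_\e\psi\|$. On the spectrum of $\psi_\infty$ we have $|k|\le|\Lambda|/M$. We fix $M$, depending on $M_0$, so that this term is absorbed. With \eqref{W}, this proves \eqref{main} for $\psi_\infty$.

\underline{Estimate of $\psi_K$.} Take a Schwartz function $\theta$ on $\R^2$ with $\|\theta\|=1$ and spectrum in the unit ball. For $z\in\R\times[0,2\pi)$, put $\theta_z=K^{1/2}\theta(K^{1/2}(\cdot-z))$. Regarding $g$ as a periodic function of $x\in\R$, we have $\int\|\theta_zg\|^2dz=\|g\|^2$.

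Let $L_z$ be $L$ with $U$ frozen at $(t,x)=z$. Then
\[
L_z(\theta_z\psi_K)=\theta_zL\psi_K+\theta_z(L_z-L)\psi_K+[L_z,\theta_z]\psi_K.
\]
In the second term, the Lipschitz bound on the coefficients gains $K^{-1/2}$ and $\pa_x$ costs $K$. For the third, the symbol of $L_z$ is a polynomial in $(\tau,k)$. Since $\e^2K\le\nu K\ls1$, its derivatives of order $l\ge1$, applied to $\psi_K$, are $O(K^{1-l}\|\om_K\|)$. Each derivative of $\theta_z$ costs $K^{1/2}$. Thus, with $N_K=R_K+K^{1/2}\|\om_K\|$,
\[
\int\big(\|L_z(\theta_z\psi_K)\|^2+\|L_z(\theta_z\tilde\psi_K)\|^2\big)dz\ls N_K^2.
\]

The vertical mean carries no freezing error. In Case S it vanishes by parity, and in Case H
\[
\int_0^1L_z(\theta_z\psi_K)dy=-\theta_z\pa_y\om_K\Big|_{y=0}^{y=1}=\theta_z\int_0^1L\psi_K\,dy.
\]
Multiplication by $\theta_z$ changes $c$ by $O(K^{-1/2})$ on the spectrum. So the Fourier transforms of $\theta_z\psi_K$ and $\theta_z\tilde\psi_K$ agree on $\{|c|\ge c_1\}$, and the second one is supported in $\{|c|\ge c_1/8\}$. Also, in the norm of $L^2(dz;L^2)$, we have $[\Delta_\e,\theta_z]\psi_K=O(K^{-1/2}\|\om_K\|)$ and $\pa_y[\Delta_\e,\theta_z]\tilde\psi_K=O(\|\om_K\|)$.

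We apply \eqref{P1} to $\theta_z\psi_K$, use Plancherel's theorem, and integrate in $z$:
\[
N_K^2\ls\eta^2N_K^2+(1+C_\eta^2)\big(R_K^2+K^{-1/2}N_K^2+K^{1/2}\|\varphi\pa_y\tilde\om_K\|^2\big).
\]
Next we apply \eqref{P3} to $\theta_z\tilde\psi_K$, with a second parameter $\eta'$, and insert the result in \eqref{W}:
\[
K^{1/2}\|\varphi\pa_y\tilde\om_K\|^2\ls R_KN_K+(K^{-1/2}+\eta')N_K^2.
\]
Choose $\eta$ small, then $\eta'$ small, which fixes $\varrho$, and then $\ga_0$ large. Since $K\gtrsim\ga$, we get $N_K\ls R_K$. Then \eqref{P2} gives $\|\pa_y\psi_K\|\ls K^{-2/3}R_K$, and \eqref{W} gives $\|\varphi\pa_y\om_K\|\ls K^{-1/6}R_K$. Summing by means of \eqref{sum} proves \eqref{main}.

\underline{Return to \eqref{lin}.} If $\ga\nu$ is large, then $|k|\ll|\Lambda|$ everywhere, and $L$ is invertible by \eqref{res} and a Neumann series. Changing $\ga$ adds a multiple of $\om$ to $L\psi$. So \eqref{main} propagates invertibility to all $\ga\ge\ga_0$. These Neumann series preserve the property of vanishing for $t<0$.

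Let $\psi=e^{-\ga t}\int_0^yu_{\ne}$, which is clamped, and let $\Omega=\curl W$. The curl of \eqref{lin} is
\[
(\pa_t-\nu\pa_x^2-\pa_y^2+U\pa_x+V\pa_y)\om+u\pa_x\Omega+v\pa_y\Omega=\curl f.
\]
We use $|V|\ls\varphi$, and integrate by parts in $x$ in the mean of this equation. This shows that, on $(0,T)$,
\[
\|L\psi\|\ls\mathcal E:=\|(\curl f,P_0f_1)\|_{L^2_\ga L^2}+\|w\|_{L^2_\ga Y^0}.
\]
As $\nu>0$, the initial value problem for $L$ has at most one solution, by the energy estimate. Hence $\psi=L^{-1}(\mathbf 1_{(0,T)}L\psi)$ on $(0,T)$, and \eqref{main} applies to $w_{\ne}$.

The mean $P_0u$ solves the Stokes equation with force $P_0f_1-\pa_yP_0(Uv+Vu)$. This force is $O(\mathcal E)$, again by integration by parts in $x$. So $\ga^{1/2}\|P_0\om\|_{L^2_\ga L^2}\ls\mathcal E$. Testing the mean vorticity equation with $e^{-2\ga t}\varphi^2P_0\om$ gives $\ga^{1/4}\|\varphi\pa_yP_0\om\|_{L^2_\ga L^2}\ls\mathcal E$. Altogether the left side in Proposition \ref{pro:key} is $O(\mathcal E)$, and the last term of $\mathcal E$ is absorbed for large $\ga$. \qed

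\section{The Orr-Sommerfeld equation: Proof of Proposition \ref{pro:OS}}

In this section we consider sequences of solutions of \eqref{OS} with $k\to\infty$, $c\to c_*$, and $U\to U_*$ in $C^3$, where $U(0)=U(1)=0$ and $U_*$ is unimodal. We omit the index and pass freely to subsequences. Constants may depend on the sequence. Let $\sigma=\Im c$, and let $a$ be the zero of $U'$, so that $|U'|\asymp|y-a|$.

\subsection{The boundary layers}
For $j=0,1$, put
\[
y_j=|y-j|,\quad\mu_j=|U'(j)|,\quad b_j=(k\mu_j)^{1/3},\quad z_j=k^{1/3}\mu_j^{-2/3}c,\quad\delta=(k^{2/3}+k|c|)^{-1/2}.
\]
The function $\varpi_j=-b_jA'(z_j+b_jy_j)/A(z_j)$ solves $\frac ik\varpi_j''=(c+\mu_jy_j)\varpi_j$. By Lemma \ref{lem:Rom} and \eqref{asy}, for some $\kappa_0>0$,
\[
\Big|\frac{A(z_j+b_jy_j)}{A(z_j)}\Big|\le e^{-\kappa_0y_j/\delta},\qquad|\varpi_j|+\delta|\varpi_j'|\ls\delta^{-1}e^{-\kappa_0y_j/\delta},\qquad|\varpi_j(j)|\gtrsim\delta^{-1}.
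\]
We can therefore write
\[
\om=\zeta+m_0\varpi_0+m_1\varpi_1,\qquad\zeta(0)=\zeta(1)=0.
\]
Let $|m|=|m_0|+|m_1|$, and let $\phi\in H^1_0$ solve $\phi''-\alpha^2\phi=\zeta$. The Green function and Hardy's inequality give $\|\psi-\phi\|_{L^\infty}\ls\delta|m|$ and $\|\psi-\phi\|_1\ls\delta^{1/2}|m|$. Since $U+\mu_jy_j=O(y_j^2)$,
\begin{equation}\label{slip}
(U-c)\zeta-U''\phi+\frac ik\zeta''=g,\qquad\|g\|\le\|f\|+C\delta|m|.
\end{equation}

As $\psi$ is clamped, $\int\om e_j=0$ for $e_j=\sinh(\alpha(1-y_j))/\sinh\alpha$ (equal to $1-y_j$ if $\alpha=0$). These functions satisfy $|e_j-e^{-\alpha y_j}|\le y_j$, $0\le e_{1-j}\le y_j$ and $|e_j'|\le1/y_j$. Hence $\int\varpi_je_{1-j}=O(\delta)$ and
\[
\Big|\int_0^1\varpi_je_j\,dy-1\Big|\le\alpha\int_0^\infty e^{-\alpha y-\kappa_0y/\delta}dy+C\delta=\frac{\alpha\delta}{\alpha\delta+\kappa_0}+C\delta.
\]
We have $\alpha\delta\le1$, because $\alpha^2\le k\sigma$. It follows that
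\begin{equation}\label{m}
|m|\ls\sum_j\Big|\int\zeta e_j\Big|,\qquad\text{and}\qquad m_j=-\int\zeta e_j+o(|m|)\ \text{ if }\alpha\to0.
\end{equation}

We now introduce the scales of the critical layer. If $c_*\ne\min U_*$, put $s=1$ and $\kappa=k$. If $c_*=\min U_*$, take any sequence $\kappa\to\infty$ with $\kappa\le k$, and put $s=|c-U(a)|^{1/2}+\kappa^{-1/4}$. In both cases let
\[
d=(\kappa s)^{-1/3},\qquad c'=c+isd,\qquad\varsigma=|y-a|+s,\qquad B=d\|\zeta'\|+(sd)^{-1}\|g\|.
\]
Then $d\le\kappa^{-1/4}\le s$, $sd\ge\kappa^{-1/2}$, $k^{-1}\le sd^3$ and $|c'-U(a)|\asymp s^2$. Let $\mathcal Y$ consist of the minimum points of $|U-\Re c|$ on $[0,a]$ and on $[a,1]$. Then
\begin{equation}\label{low}
|U-c'|\gtrsim\varsigma\,(\dist(y,\mathcal Y)+d).
\end{equation}
Indeed, if $\Re c-U(a)\gtrsim s^2$, then $|U-\Re c|\gtrsim\varsigma\dist(y,\mathcal Y)$; otherwise $|U-c'|\gtrsim\varsigma^2$. In particular $|U'/(U-c')|\ls d^{-1}$.

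Testing \eqref{slip} with $\bar\zeta/(U-c')$ and using \eqref{low}, we find
\[
\|\zeta\|^2\ls d^{1/2}\|\zeta\|_{L^4}^2+B^2+\big(B+\|\phi/(U-c')\|\big)\|\zeta\|.
\]
Since $d^{1/4}\|\zeta\|_{L^4}\ls\|\zeta\|^{3/4}B^{1/4}$, this gives
\begin{equation}\label{zeta}
\|\zeta\|\ls B+\|\phi/(U-c')\|.
\end{equation}

\subsection{Away from the critical value}
Here $d=k^{-1/3}$. Define the dispersion function
\[
\cD=\alpha^2\int_0^1U^2dy+id\sum_{j=0,1}\mu_j^{5/3}h(z_j).
\]

\begin{lemma}\label{lem:I}
Let $c_*\ne\min U_*$. Then
\begin{equation}\label{I1}
\delta^{1/2}\|\om\|+(|c|+d+\alpha^2)^{-1}\Big|\int f\Big|\ls\|\psi\|_1+k^{1/6}\|f\|.
\end{equation}
Assume moreover that $\|\psi\|_1=1$ and $k^{1/6}\|f\|\to0$. Then along a subsequence $\alpha\to\alpha_*<\infty$ and $\psi\to\psi_*\ne0$ in $H^1_0$, and $(U_*,c_*,\alpha_*,\psi_*)$ solves the equation in \eqref{Ray}. If $c_*=0$, then $\alpha_*=0$, $\psi_*=qU_*$ for a constant $q\ne0$, and
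\begin{equation}\label{disp}
\int_0^1f\,dy=-q\cD+o(|c|+d+\alpha^2).
\end{equation}
\end{lemma}

\begin{proof}
\underline{Bounds on $\zeta$.} Put $E=d^{1/2}\|\zeta\|+d^{3/2}\|\zeta'\|+d^{-1/2}\|g\|$. Testing \eqref{slip} with $\bar\zeta$ gives
\begin{equation}\label{en}
\sigma\|\zeta\|^2+d^3\|\zeta'\|^2\le\Big|\Im\int U'''\phi\bar\phi'\Big|+\|g\|\|\zeta\|.
\end{equation}
With \eqref{zeta} and \eqref{low}, we obtain $E\ls\|\phi\|_1+d^{-1/2}\|g\|$.

\underline{An approximate inverse.} For $\Im\xi\le0$, let $S(\xi)=i\int_0^\infty e^{-it\xi-t^3/3}dt$. Then $\xi S+iS''=1$ and $|S^{(l)}|\ls\langle\xi\rangle^{-1-l}$. Moreover $S-(\xi-i)^{-1}$ is $O(\langle\xi\rangle^{-2})$, so it has a primitive which is $O(\langle\xi\rangle^{-1})$. Fix a smooth $\beta(y)>0$ equal to the constant $|U_*'(y_*)|^{2/3}$ near each root $y_*\in[0,1]$ of $U_*=c_*$. Put
\[
r=(d\beta)^{-1}S(\xi),\qquad\xi=(U-c)/(d\beta).
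\]
Near a root, $(U-c)r+id^3r''-1=i(U'^2\beta^{-3}-1)S''(\xi)+O(d)$. Elsewhere this quantity is $O(d^3)$. Hence
\[
\|(U-c)r+id^3r''-1\|=o(d^{1/2}),\qquad d^{1/2}\|r\|+d\|r\|_{L^\infty}+d^2\|r'\|_{L^\infty}\ls1.
\]
Near a root, $U'r$ is the derivative of $\log(U-c-id\beta)+O(\langle\xi\rangle^{-1})$, which converges in $L^2$. Therefore $r\to r_*=(U_*-c_*-i0)^{-1}$ strongly in $H^{-1}(0,1)$.

Test \eqref{slip} with $r\chi$, where $\chi\in H^1_0$. Since $\int\zeta''r\chi=\int\zeta r''\chi+\int(\zeta r'-\zeta'r)\chi'$, we get
\begin{equation}\label{weak}
\Big|\int(\zeta-rU''\phi)\chi\Big|\ls\big(d^{-1/2}\|g\|+o(E)\big)\|\chi\|_{L^\infty}+d^{1/2}E\|\chi'\|.
\end{equation}
Take $\chi_j=e_j\min(1,\varphi/d)$. It satisfies $\|\chi_j'\|\ls d^{-1/2}$, $|\varphi\chi_j'|\ls1$ and $\|e_j-\chi_j\|\ls d^{1/2}$. So
\begin{equation}\label{trace}
\int\zeta e_j=\int rU''\phi\chi_j+O(E).
\end{equation}
By Hardy's inequality, $\|U''\phi\chi_j\|_{H^1}\ls\|\phi'\|$. Thus \eqref{m} gives $|m|\ls\|\phi\|_1+d^{-1/2}\|g\|$. As $\delta\le d$, the terms in $|m|$ coming from $g$ and $\psi-\phi$ can be absorbed, and
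\[
E+|m|+\|\phi\|_1\ls\|\psi\|_1+k^{1/6}\|f\|.
\]
This bounds $\delta^{1/2}\|\om\|$.

\underline{The mean of $f$.} Integrating \eqref{OS} gives, up to exponentially small multiples of $|m|$,
\begin{equation}\label{mean}
\int f=-\alpha^2\int(U-c)\psi+\frac ik\big(\zeta'(1)-\zeta'(0)\big)+id\sum_jm_j\mu_j^{2/3}h(z_j).
\end{equation}
Testing \eqref{slip} with $(1-y_j/d)_+$ gives
\begin{equation}\label{dz}
k^{-1}|\zeta'(j)|\ls(|c|+d)\big(E+d^{1/2}\|\phi'\|\big).
\end{equation}
This completes the proof of \eqref{I1}.

\underline{Passage to the limit.} Now $\|\phi\|_1\to1$ and $d^{-1/2}\|g\|\to0$. Let $\phi\rightharpoonup\psi_*$ in $H^1_0$. By \eqref{weak}, $\phi''-\alpha^2\phi-r_*U_*''\phi\to0$ in $H^{-1}$. Multiplication by an element of $H^{-1}$ is compact from $H^1_0$ to $H^{-1}$, since $H^1_0$ is an algebra and smooth functions are dense in $H^{-1}$. Testing with $\bar\phi$ therefore gives $\langle r_*,U_*''|\psi_*|^2\rangle=-1$. So $\psi_*\ne0$, $\alpha$ is bounded, the convergence is strong, and $\psi_*$ solves the limit equation.

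Let $c_*=0$. Lemma \ref{lem:gs} gives $\alpha_*=0$ and $\psi_*=qU_*$. Then $\Im\int U'''\phi\bar\phi'\to0$. Also $d^{1/2}\|\phi/(U-c')\|\to0$, because $d|U-c'|^{-2}$ is bounded in $L^1$ and concentrates at the walls, where $\psi_*=0$. So $E\to0$ by \eqref{en} and \eqref{zeta}. Since $\phi\chi_j\to qU_*(1-y_j)$ in $H^1_0$, \eqref{trace} and \eqref{m} give
\[
m_j\to-q\int_0^1U_*''(1-y_j)dy=-q|U_*'(j)|.
\]
Inserting this and \eqref{dz} in \eqref{mean}, we obtain \eqref{disp}.
\end{proof}

\subsection{Near the critical value}

\begin{lemma}\label{lem:II}
Let $c_*=\min U_*$, and let $\|F\|$ be bounded. Then
\[
\|\om\|=O(k^{-1/2}),\qquad\|\psi\|_1=O(k^{-3/4}),\qquad\|\psi\|=o(k^{-3/4}).
\]
If moreover $\|\varphi\om'\|=o(k^{-1/4})$, then $\|\om\|=o(k^{-1/2})$.
\end{lemma}

\begin{proof}
Here $s\to0$, $\sigma\to0$ and $\delta\asymp k^{-1/2}$. On $H^1_0$ we use the norm $\|\chi\|_*^2=\|\chi\|_1^2+\|\chi/\varsigma\|^2$. We have $|\chi|^2\ls\varsigma\|\chi\|_*^2$, so \eqref{low} gives, for $p>1$,
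\begin{equation}\label{Lp}
\Big\|\frac\chi{U-c'}\Big\|_{L^p}\ls s^{-\frac12}d^{\frac1p-1}\|\chi\|_*,\qquad
d\,\Big\|\Big(\frac\chi{U-c'}\Big)'\Big\|\ls(sd)^{-\frac12}\|\chi\|_*.
\end{equation}

\underline{An inviscid estimate.} Let $H=-\pa_y^2+\alpha^2+U''/(U-c')$. We claim that for all $\phi\in H^1_0$
\begin{equation}\label{LAP}
\|\phi\|_*\ls\sup\{|\langle H\phi,\chi\rangle|:\|\chi\|_*\le1\}.
\end{equation}
Suppose that $\|\phi\|_*=1$ and that the right side tends to zero. The weak limit of $\phi$ vanishes at the critical point. It is zero if $\alpha\to\infty$. Otherwise it solves the equation of Lemma \ref{lem:gs} on each side of that point, with $\Theta=U_*-\min U_*$, and is again zero.

Next, the functions $s^{-1/2}\phi(a+sY)$ have a weak local limit $\Phi$, with $\Phi'$ and $\Phi/\langle Y\rangle$ in $L^2(\R)$. It is zero if $\alpha s\to\infty$. Otherwise $\alpha s\to\alpha_1$, $\alpha_1\Phi\in L^2$, and
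\[
\Phi''-\alpha_1^2\Phi=\frac{2\Phi}{Y^2-C-i0},\qquad C\ne0,\quad\Im C\ge0.
\]
By density we may test with $\bar\Phi$. This gives $\Phi=0$ unless $C>0$. If $C>0$, the imaginary part gives $\Phi(\pm\sqrt C)=0$, so $\Phi\in H^2_{loc}$. Then $\Phi=0$ for $|Y|>\sqrt C$, where the potential is positive. Lemma \ref{lem:gs} and the continuity of $\Phi'$ give $\Phi=0$ in between.

Thus, for fixed $R$ and $\eta$, the regions $|y-a|\le2Rs$ (with a smooth cutoff) and $|y-a|\ge\eta$ contribute $o(1)$ to $\|\phi/\varsigma\|^2$ and to $\int U''|\phi|^2/(U-c')$. For the first region we use that the rescaled potential converges strongly in $H^{-1}_{loc}$. On $Rs\le|y-a|\le\eta$ we have $\Re\frac{U''}{U-c'}\ge\varsigma^{-2}$, if $R$ is large and $\eta$ is small. So $\Re\langle H\phi,\phi\rangle\ge1-o(1)$, a contradiction. This proves \eqref{LAP}.

We return to the solution of \eqref{slip}, which reads $(U-c')H\phi=-g+isd\zeta+\frac ik\zeta''$. By \eqref{LAP}, and \eqref{Lp} with $p=2$ and $p=\frac43$, we have $(sd)^{-1/2}\|\phi\|_*\ls B+d^{1/4}\|\zeta\|_{L^4}$. Combining this with \eqref{zeta} and \eqref{Lp},
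\begin{equation}\label{II1}
\|\zeta\|+(sd)^{-1/2}\|\phi\|_*\ls B\le\kappa^{-1/4}\|\zeta'\|+\kappa^{1/2}\|g\|.
\end{equation}

\underline{A local energy estimate.} We use the convexity weight of \cite{Gr,MW} near $a$ only. Choose $\rho\asymp1$, bounded in $C^1$, such that $\rho_1=\rho U''-1$ vanishes in a fixed neighborhood of $a$. Since $\int\phi\bar\zeta$ is real, $\Im\int\rho U''\phi\bar\zeta=\Im\int\rho_1\phi\bar\zeta$. Testing \eqref{slip} with $\rho_1\bar\phi/(U-\Re c)$ shows that
\[
\Big|\Im\int\rho_1\phi\bar\zeta\Big|\ls\|\phi\|(\|g\|+\sigma\|\zeta\|)+k^{-1}\|\phi'\|\|\zeta'\|.
\]
Now test \eqref{slip} with $\rho\bar\zeta$, take the imaginary part, and use $\|\phi\|_1\ls\|\zeta\|$:
\[
k^{-1}\|\zeta'\|^2\ls\big(\|g\|+k^{-1}\|\zeta'\|+\sigma\|\phi\|\big)\|\zeta\|-\tfrac1C\sigma\|\zeta\|^2
\ls\big(\|g\|+k^{-1}\|\zeta'\|\big)\|\zeta\|+\sigma\|\phi\|^2.
\]
Take $\kappa=k$, so that $k^{-1}=sd^3$. By \eqref{II1}, $d^2\|\zeta'\|^2\ls(sd)^{-1}\|g\|B+(d^2+\sigma)B^2$. Hence $B\ls(sd)^{-1}\|g\|$, and
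\begin{equation}\label{II2}
\|\zeta\|\ls k^{1/2}\|g\|,\qquad\|\phi\|_*\ls k^{1/4}\|g\|,\qquad k^{-1}\|\zeta'\|\ls\|g\|.
\end{equation}
The weak limit of $\phi/(k^{1/4}\|g\|)$ vanishes at the critical point. By \eqref{slip} and \eqref{II2}, it solves the homogeneous Rayleigh equation on each side, unless $\alpha\to\infty$. As before it is zero. So $\|\phi\|=o(k^{1/4})\|g\|$.

\underline{The walls.} Let $\chi_0$ be a fixed cutoff, equal to $1$ near the walls and to $0$ near $a$. Test \eqref{slip} with $\chi_0^2\bar\zeta$, and combine the real and imaginary parts. We get
\[
\|\chi_0\zeta\|+k^{-1/2}\|\chi_0\zeta'\|\ls\|\phi\|+\|g\|+k^{-1/2}\|\zeta\|=o(k^{1/4})\|g\|.
\]
Two integrations by parts give $\int\zeta e_j(1-\chi_0)=O(\|\phi\|)$. So $|m|=o(k^{1/4})\|g\|$ by \eqref{m}. Then \eqref{slip} gives $\|g\|\ls\|f\|\ls k^{-1}$, and $|m|=o(k^{-3/4})$. Since $\|\varpi_j\|+\|\varphi\varpi_j'\|\ls k^{1/4}$, the first three assertions follow from \eqref{II2} and the bound on $\|\phi\|$. We also obtain
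\[
\|\zeta'\|\ls\|\varphi\om'\|+o(k^{-1/4}).
\]
If this is $o(k^{-1/4})$, use \eqref{II1} with $\kappa/k\to0$ slowly enough. It gives $\|\zeta\|=o(k^{-1/2})$, which proves the last assertion.
\end{proof}

\subsection{Proof of Proposition \ref{pro:OS}}
Consider a sequence as in the proposition, with $U_*\in\cK$ and $c_*\ne\min U_*$. We claim that
\begin{equation}\label{nonres}
\|\psi\|_1\ls k^{1/6}\|f\|+(|c|+k^{-1/3})^{-1}\Big|\int f\Big|.
\end{equation}
If not, normalize $\|\psi\|_1=1$, so that the right side tends to zero along a subsequence. By Lemma \ref{lem:I} and the stability of $U_*$, we have $c_*=0$ and $\psi_*=qU_*\ne0$. In Case S this is impossible, since $\psi_*$ is odd. In Case H, \eqref{disp} gives $\cD=o(|c|+k^{-1/3})$ with $\alpha=0$, contrary to Lemma \ref{lem:Airy}.

By \eqref{nonres} and \eqref{I1},
\begin{equation}\label{fin}
\begin{aligned}
k^{1/2}\|\om\|&\ls k^{-1/12}\|F\|+\Big|\int F\Big|,\\
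\|\psi\|_1&\ls\big(k^{-5/6}+(k|c|+k^{2/3})^{-1}\big)\|F\|.
\end{aligned}
\end{equation}

Suppose that \eqref{P1} fails for some $\eta$, whatever $C_\eta,k_0,\varrho$. Then there is a sequence with $U_*\in\cK$, $k^{1/2}\|\om\|=1$ and $\|F\|\le1/\eta$, along which the bracket in \eqref{P1} tends to zero. This contradicts \eqref{fin} if $c_*\ne\min U_*$. If $c_*=\min U_*$, then $|c_*|>c_1$, and it contradicts Lemma \ref{lem:II}. The bounds \eqref{P2} and \eqref{P3} follow from \eqref{fin} and Lemma \ref{lem:II} in the same way. \qed

\section{The dispersion relation: Proof of Lemma \ref{lem:Airy}}

The sum in the lemma is holomorphic near $\{\Im z\ge0\}$, and is asymptotic to $-i(\mu_0+\mu_1)z$ there. If $\mu_0=\mu_1$, it has no zero in this half-plane, because the zeros of $\Ai'$ are negative. By continuity of the number of zeros in $(\mu_0,\mu_1)$, it is enough to exclude real zeros.

For $r\in\R$, put
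\[
M(r)=A(-r),\quad m=|M|^2,\quad n=|M'|^2,\quad J=\Im(M''\overline{M'}),\quad Q=M''\overline M.
\]
Thus $h(-r)=Q/m$. By Lemma \ref{lem:Rom}, $|M|'\ge|M|/3$. From $M'''=irM'$ we find
\begin{equation}\label{ode}
J'=rn,\qquad n'''=4rJ,\qquad(M'\overline M)'=Q+n,\qquad Q'=irM'\overline M+\tfrac12n'+iJ.
\end{equation}
In particular $\Im Q'=\frac r2m'+J$. Both $J$ and $Q$ vanish at $-\infty$. Hence $J<0$ and $\Im Q<0$ for $r\le0$, which excludes zeros with $z\ge0$.

For $z<0$ we need the inequalities
\begin{equation}\label{num}
J(1)>0,\quad\Im Q(1)>0,\quad\Re Q>0\text{ on }[0,2],\quad3\Re Q>m\text{ on }[0,1].
\end{equation}
We check them on the Taylor series at $r=0$, whose coefficients we denote by subscripts. We have $M(0)=\frac13e^{i\pi/6}$, $M'(0)=a_1$ and $M''(0)=a_2e^{-i\pi/6}$, where $a_1=\Ai(0)=0.3550280\ldots$ and $a_2=-\Ai'(0)=0.2588194\ldots$. So $J_0=-a_1a_2/2$, and
\begin{gather*}
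(n_0,\dots,n_5)=\big(a_1^2,\ \sqrt3a_1a_2,\ a_2^2,\ 0,\ -\tfrac1{12}a_1a_2,\ 0\big),\qquad m_0=\tfrac19,\quad m_1=a_1/\sqrt3,\\
Q_0=\tfrac13a_2e^{-i\pi/3},\qquad Q_1=a_1a_2e^{-i\pi/6},\qquad Q_2=\tfrac12a_2^2+\tfrac16a_1e^{i\pi/3}.
\end{gather*}
By \eqref{ode}, the other coefficients are given by
\begin{gather*}
n_{p+6}=\frac{4n_p}{(p+2)(p+4)(p+5)(p+6)},\qquad m_{p+2}=\frac{2(\Re Q_p+n_p)}{(p+1)(p+2)},\\
Q_{p+3}=\frac{n_{p+3}}2+\frac i{p+3}\Big(\frac{Q_p+n_p}{p+1}+\frac{n_p}{p+2}\Big).
\end{gather*}
In units of $10^{-5}$, with errors below one unit, they are
\[
\begin{array}{c|rrrrrrrrr}
p&0&1&2&3&4&5&6&7&8\\\hline
n_p&12604&15915&6699&0&-766&0&210&101&20\\
\Re Q_p&4314&7958&6308&2490&191&-342&-217&-73&-15\\
\Im Q_p&-7471&-4594&5124&7740&4310&1202&104&-35&-7\\
m_p&11111&20498&16918&7958&2168&249&-38&-16&0
\end{array}
\]
In units of $10^{-6}$, the numbers $|Q_9|,|Q_{10}|,|Q_{11}|$ are at most $33$, $15$, $2.5$, and $|n_9|,\dots,|n_{14}|$ are at most $0$, $7.1$, $0$, $0.8$, $0.27$, $0.04$. By induction, $2|n_p|$, $|Q_p|$ and $|m_p|$ are at most $3^{-p}$ for all $p\ge9$. So on $[0,2]$ the remainders of $n$, $Q$ and $m$ after degree $8$ are at most $3(r/3)^9$.

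The table gives $J(1)=J_0+\sum n_p/(p+2)>0.08$ and $\Im Q(1)>0.06$. The Taylor polynomial of $\Re Q$, minus $3(r/3)^9$, exceeds $0.2$ at $r=2$. That of $3\Re Q-m$, minus $12(r/3)^9$, exceeds $0.02$ at $r=1$. Each of these two polynomials is positive at $0$ and has one sign change in its coefficients. By Descartes' rule, it is positive on the whole interval. This proves \eqref{num}.

From \eqref{num} and \eqref{ode}, $J>0$ and $\Im Q>0$ on $[1,\infty)$. Next, $|A_1(0)/A(0)|=3a_2<0.8$ by \eqref{hid}. Using \eqref{hid} again and $|M|'\ge|M|/3$, we get for $r\ge0$
\[
|\Re h(-r)|\le\frac{|A_1(0)|+\int_0^r|M|}{|M(r)|}\le3-2.2e^{-r/3}.
\]
The right side is concave, positive at $0$, and less than $1.871<2^{5/2}/3$ at $r=2$. So $|\Re h(-r)|<r^{5/2}/3$ for $r\ge2$.

Now let $z<0$ and $r_j=\mu_j^{-2/3}|z|$; we may assume $r_0\le r_1$. The sum in the lemma equals
\[
|z|^{5/2}\big(r_0^{-5/2}h(-r_0)+r_1^{-5/2}h(-r_1)\big).
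\]
If $r_0\ge1$, its imaginary part is positive. If $r_1\le2$, its real part is positive. If $r_0<1$ and $r_1>2$, the first term in the bracket has real part greater than $\frac13$, and the second has real part greater than $-\frac13$. So the sum never vanishes. \qed

\section{Instability beyond Gevrey class $\frac32$: Proof of Theorem \ref{thm:sharp}}

We work in case (Q) near the Poiseuille flow $U=y(y-1)$, which is a steady solution for every $\e$. Here $\nu=\e^2$ and $\mu_0=\mu_1=1$. With $z=k^{1/3}c$,
\[
k^{1/3}\cD=2D_b(z),\qquad D_b(z)=b+ih(z),\qquad b=\e^2k^{7/3}/60.
\]
By \eqref{hid}, \eqref{asy} and Rouch\'e's theorem, for large $b$ the function $D_b$ has a zero $z_*$ within $\frac12b^{-1/2}$ of $-b-e^{-i\pi/4}b^{-1/2}$. Thus $\Im z_*>0$. Fix such a $b$. Avoiding a countable set, fix $\Gamma\in(0,\Im z_*)$ such that, for every integer $j\ge1$, $D_{j^{7/3}b}$ has no zero on the line $\Im z=\Gamma j^{-2/3}$. For a large integer $k$, put
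\[
\e=(60b)^{1/2}k^{-7/6},\qquad\ga=\Gamma k^{2/3}\asymp\e^{-4/7},\qquad T_k=1/\log k,\qquad\delta_k=e^{-\ga T_k/2}.
\]

\subsection{The linear problem}
At wave number $l$ and growth rate $\lambda$, the linearized equation is \eqref{OS} with $l$ in place of $k$, $\alpha=\e|l|$ and $-ilc=\lambda+\alpha^2$. The first assertion below is the classical instability of \cite{Lin,GGN}, in the form that we need.

\begin{lemma}\label{lem:TS}
For large $k$ there is an eigenfunction $\psi_k$ of wave number $k$, with $\|\psi_k\|_1=1$, whose growth rate satisfies $k^{-2/3}\Re\lambda_k\to\Im z_*$. Moreover, if $l\in k\mathbb Z$ and $\Re\lambda=\ga$, every solution of the resolvent equation with a force $\mathbf f\in L^2$ satisfies
\begin{equation}\label{line}
\|\om\|\ls\e^{-3/14}\|\mathbf f\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $z$ lie in a small closed disc around $z_*$. Consider \eqref{OS} with $f$ an unknown constant and $\psi(\frac12)$ prescribed. This is a Fredholm problem of index zero, holomorphic in $z$. By \eqref{I1}, its solutions satisfy $|f|\ls k^{-1/3}\|\psi\|_1$. So, by Lemma \ref{lem:I}, normalized solutions accumulate only at nonzero multiples of $U$. The problem is therefore uniquely solvable for large $k$. If $\psi(\frac12)=U(\frac12)$, then $k^{1/3}f\to-2D_b$ uniformly on the disc, by \eqref{disp}. Hurwitz's theorem gives the eigenfunction.

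Next we show that $\|\om\|\ls\ga^{-1/2}\|F\|$ for a vorticity source $F\in L^2$. If $l=0$ or $|c|$ is large, this follows from \eqref{res}. Otherwise consider a sequence with $l=jk>0$ and $c$ bounded. If $c_*=\min U$, or if \eqref{nonres} holds, we have $\|\om\|\ls l^{-1/2}\|F\|$. In the remaining case, Lemmas \ref{lem:I} and \ref{lem:convex} give
\[
c\to0,\qquad\alpha\to0,\qquad\cD=o(|c|+l^{-1/3}+\alpha^2).
\]
By Lemma \ref{lem:Airy}, $\alpha^2\asymp|c|+l^{-1/3}$. If $j$ is constant along a subsequence, then $l^{1/3}c$ accumulates at a zero of $D_{j^{7/3}b}$ on the excluded line. So $j\to\infty$, and
\[
\delta/\sigma\ls(l\alpha^2)^{-1/2}\,l/\ga\ls j^{-1/2}\to0.
\]
As $U'''=0$, \eqref{en}, \eqref{slip} and \eqref{m} give $\sigma\|\zeta\|\le\|f\|+C\delta\|\zeta\|$. Hence $|m|+\|\zeta\|\ls\ga^{-1}\|F\|$. Since $\delta^{-1}\le l^{1/2}\le\e^{-1/2}\le\ga$, the bound on $\om$ follows.

Finally let $F=\curl\mathbf f$. First solve the equation with $\lambda+C/\e$ in place of $\lambda$. For large $C$, the energy estimate gives a solution with $\|\om_1\|\ls\e^{1/2}\|\mathbf f\|$. The remainder has vorticity source $C\om_1/\e$. So $\|\om\|\ls(\ga\e)^{-1/2}\|\mathbf f\|$, which is \eqref{line}.
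\end{proof}

By \eqref{I1} and the equation, each derivative of $\psi_k$ is bounded by a power of $k$.

\subsection{Construction of the datum}
Let $\chi(x)$ be a real function of Gevrey class $\frac43$, and put
\[
\tilde u=U+\delta_k\chi(x)\Re(e^{ikx}\psi_k'),\qquad
\beta_j(x)=\int_0^1(\pa_y^2\tilde u-\pa_x\tilde u^2)dy-\pa_y^2\tilde u|_{y=j}\quad(j=0,1).
\]
We correct $\tilde u$ to make it compatible. Take $\rho\in C_c^\infty([0,1))$ with zero integral, equal to $y^2/2$ near $0$, and put $\rho_j=\ell^2\rho(y_j/\ell)$. Here $\ell$ is a fixed negative power of $k$, chosen below. Take also $\rho_2\in C_c^\infty(0,1)$ with $\int\rho_2=0$ and $\int U\rho_2=1$. Define
\[
u_{k,\chi}=\tilde u+\beta_0\rho_0+\beta_1\rho_1+\beta_2\rho_2,
\]
where $\beta_2(x)$ is the small root of the quadratic equation $\int_0^1u_{k,\chi}^2dy=\int_0^1\tilde u^2dy$. This root is obtained by contraction in any Banach algebra of functions of $x$ in which $\tilde u-U$, $\beta_0$, $\beta_1$ are small. Its norm is at most $C\ell^3$ times that of $(\beta_0,\beta_1)$.

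The datum $u_{k,\chi}$ is compatible, has the same flux as $U$, and depends locally on $\chi$. For $0<\theta<\frac23$, the number $\delta_k$ is smaller than every power of $e^{-k^\theta}$. Working in the algebra with Fourier weight $\langle l\rangle^{12}e^{\langle l\rangle^\theta}$, we get, for fixed $\chi,\theta,r$,
\begin{equation}\label{small}
\|e^{\langle D_x\rangle^\theta}(u_{k,\chi}-U)\|_{H^{12,r}}\to0\qquad(k\to\infty).
\end{equation}

For $\chi\equiv1$ the datum is $2\pi/k$-periodic. Let $(U,0)+w$ be the corresponding solution of \eqref{ANS}. Then
\[
w(0)=\delta_k\big(\Re(e^{ikx}w_k)+w_c\big),\qquad w_k=(\psi_k',-i\e k\psi_k),\qquad\|w_c\|_{H^2}\le k^C\ell^{1/2}.
\]
We choose $\ell$ so that $\|w_c\|_{H^2}\le k^{-3}$.

\begin{lemma}\label{lem:escape}
For large $k$, there is a first time $t_*\in(0,T_k]$ at which $\|w\|_{L^\infty}=\e^{5/4}$.
\end{lemma}

\begin{proof}
Suppose that $\|w\|_{L^\infty}<\e^{5/4}$ on $[0,T_k]$. For $t<0$, put
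\[
\tilde w=\delta_k\big(\Re(e^{\lambda_kt+ikx}w_k)+e^{2\ga t}w_c\big).
\]
For $t\ge0$, let $\tilde w$ be $w$ times a cutoff which passes from $1$ to $0$ on $[\frac34T_k,T_k]$. Let $X$ be the norm of $e^{-\ga t}\curl\tilde w$ in $L^2(\R\times\cS)$. It is finite because $\Re\lambda_k>\ga$, and the negative times give $X\gtrsim\delta_k\ga^{-1/2}$.

The field $\tilde w$ is $2\pi/k$-periodic and solves the linearized system on $\R\times\cS$ with a force. In the same weighted norm, the part of the force due to $w_c$ is $O(\delta_kk^{-2})$. The cutoff contributes $O(\delta_k^{3/2}\log k)$. The nonlinear term $\e^{-1}(w\cdot\na_\e)\tilde w$ contributes at most $\e^{1/4}X$. By \eqref{line} and Plancherel's theorem,
\[
X\ls\e^{-3/14}\big(\delta_kk^{-2}+\e^{1/4}X\big).
\]
Since $\frac14>\frac3{14}$, we get $X\ls\delta_kk^{-7/4}$, a contradiction.
\end{proof}

Choose cutoffs $\chi_n$, $n\ge1$, of Gevrey class $\frac43$ with disjoint supports, such that $\chi_n=1$ on an open interval $I_n$. We set
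\[
u_0=U+\sum_{n\ge1}(u_{k_n,\chi_n}-U).
\]
Here $k_n\to\infty$ is so large that the norm in \eqref{small}, with $\theta=\frac23-\frac1{n+1}$ and $r=n+4$, is at most $2^{-n}\eta_0$. For small $\eta_0$, this datum is smooth and compatible, with the required convexity and Gevrey regularity. By Theorem \ref{thm:WP} near $U$, the lifespan of $u_p$ and the bounds on it are independent of the choice of the $k_n$. So the condition ``$k$ large'' below depends only on $I_n$, and we impose it on $k_n$.

\subsection{Localization}
Fix $n$, and write $k=k_n$, $I=I_n$, $W^\e=(u^\e,\e v^\e)$ and $W_p=(u_p,\e v_p)$. It suffices to derive a contradiction from
\begin{equation}\label{contra}
\|W^\e-W_p\|_{L^\infty}\le\e^{4/3}\qquad\text{on }[0,T_k].
\end{equation}

\underline{Finite speed of propagation.} The velocity $w^\flat=W^\e-(U,0)-w$ has zero flux, and $w^\flat(0)=0$ for $x\in I$. We claim that, for every interval $I'\Subset I$, there is $c_2>0$ such that
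\begin{equation}\label{speed}
\|w^\flat\|_{L^2((0,t_*)\times I'\times(0,1))}\le e^{-c_2/\e}.
\end{equation}
On $(0,t_*)$, both $\e^{-1}w$ and $\e^{-1}(W^\e-W_p)$ are bounded. Hence
\[
(\pa_t-\Delta_\e)w^\flat+\pa_x(u_pw^\flat)+\na_\e\cdot(B_1w^\flat)+\e^{-1}B_0w^\flat=0,
\]
with $B_0,B_1$ bounded uniformly in $\e$. Replace $u_p,B_0,B_1$ by zero outside $(0,t_*)$, and continue $w^\flat$ to $t>t_*$ by this equation. Let $\Psi$ be the clamped stream function of $w^\flat-e^{-t}w^\flat(0)$, extended by zero to $t<0$. The subtraction creates a force $f^0+\na_\e\cdot f^1$, with $f^0,f^1=O(\e^{-1})$ in $L^2$, supported in $\{t\ge0,\ x\notin I\}$.

Take $0\le\vartheta\in C_c^\infty(I)$, positive on $\overline{I'}$, with $\|\vartheta\|_{C^4}\le\eta$. Put $\psi=e^{(\vartheta(x)-Rt)/\e}\Psi$, where $R\ge1$, and define
\[
\mathcal N(\psi)^2=R\e^{-1}\|\na_\e\psi\|^2+\|\Delta_\e\psi\|^2+\||D_t|^{1/2}\langle\e D_x\rangle^{-1/2}\na_\e\psi\|^2.
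\]
The weight replaces $\pa_t$ by $\pa_t+R/\e$, and $\e\pa_x$ by $\e\pa_x-\vartheta'$. Therefore
\[
(\pa_t+R/\e-\Delta_\e)\Delta_\e\psi+\curl\pa_x\big(u_p(\pa_y\psi,-\e\pa_x\psi)\big)=\mathcal R,
\]
where, for every clamped test function $\xi$,
\[
|\langle\mathcal R,\xi\rangle|\ls\big((\eta+R^{-1/2})\mathcal N(\psi)+\e^{-1}\big)\mathcal N(\xi).
\]
Indeed, the first two terms of $\mathcal N$ control every error except $\pa_t(2\vartheta'\e\pa_x+\e\vartheta''-\vartheta'^2)\psi$. The pairing of this one with $\xi$ is at most $C\eta\||D_t|^{1/2}\langle\e D_x\rangle^{1/2}\psi\|\,\||D_t|^{1/2}\langle\e D_x\rangle^{1/2}\xi\|$, which the third term controls.

We use the standard device of testing with a Hilbert transform in time, and take
\[
\xi=\big(1+i\operatorname{sgn}(D_t)\langle\e D_x\rangle^{-1}\big)\psi.
\]
The real part of the Stokes term is $-\mathcal N(\psi)^2$. That of the transport term is $O(\e^{-1}\|\na_\e\psi\|^2)$. For the first summand of $\xi$ this follows by integration by parts, and for the second from $\|\pa_x\langle\e D_x\rangle^{-1}\|\le\e^{-1}$. With $\eta$ small and $R$ large, we get $\mathcal N(\psi)\ls\e^{-1}$. Since $t_*\le T_k\to0$, \eqref{speed} follows.

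\underline{Conclusion.} On $[0,t_*]$ the field $w$ is bounded. The energy estimate for $w$, then \eqref{Stokes}, then the energy estimate for $\pa_tw$, bound $\|\pa_tw\|_{L^\infty L^2}$ by a power of $\e^{-1}$. The steady Stokes estimate does the same for $\|w\|_{L^\infty H^2}$. By interpolation,
\begin{equation}\label{holder}
\|w\|_{C^{1/8}([0,t_*]\times\cS)}\le\e^{-C}.
\end{equation}
In particular $t_*$ is at least a power of $\e$.

Let $\mathcal M$ be the centered moving average in $x$ over the length $2\pi/k$. Then $(1-\mathcal M)w=w_{\ne}$. Apply $1-\mathcal M$ to
\[
w=\big(W_p-(U,0)\big)+(W^\e-W_p)-w^\flat.
\]
The first term gives $O(k^{-2})=O(\e^{12/7})$, because $\pa_x^2W_p$ is bounded. The second gives at most $2\e^{4/3}$. By \eqref{speed}, the third is exponentially small in $L^2$ over a period in the middle of $I'$. Together with \eqref{holder}, this yields $|w_{\ne}|\le4\e^{4/3}$ on $[0,t_*]\times\cS$.

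Write $w=(u,\e v)$. The mean $P_0u$ solves the one-dimensional Stokes equation with force $-\pa_yP_0(u_{\ne}v)$, and $|u_{\ne}v|\le16\e^{5/3}$. The semigroup of this equation maps $\pa_yg$ to a function of $L^\infty$ norm $O(t^{-3/4}\|g\|)$. Hence $|P_0u|\ls\e^{5/3}$. We conclude that $\|w(t_*)\|_{L^\infty}\le5\e^{4/3}<\e^{5/4}$, contrary to Lemma \ref{lem:escape}. So \eqref{contra} fails for every $n$, and Theorem \ref{thm:sharp} is proved. \qed

\begin{thebibliography}{99}
\bibitem{AH} Y. Almog and B. Helffer, \emph{On the stability of symmetric flows in a two-dimensional channel}, arXiv:2212.12827.
\bibitem{Br} Y. Brenier, \emph{Homogeneous hydrostatic flows with convex velocity profiles}, Nonlinearity 12 (1999).
\bibitem{CLWZ} Q. Chen, T. Li, D. Wei and Z. Zhang, \emph{Transition threshold for the 2-D Couette flow in a finite channel}, Arch. Ration. Mech. Anal. 238 (2020); arXiv:1808.08736.
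\bibitem{GIM} D. G\'erard-Varet, S. Iyer and Y. Maekawa, \emph{Improved well-posedness for the Triple-Deck and related models via concavity}, arXiv:2205.15829.
\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, \emph{Optimal Prandtl expansion around a concave boundary layer}, Anal. PDE 17 (2024).
\bibitem{GMV} D. G\'erard-Varet, N. Masmoudi and V. Vicol, \emph{Well-posedness of the hydrostatic Navier-Stokes equations}, Anal. PDE 13 (2020); arXiv:1804.04489.
\bibitem{Gr} E. Grenier, \emph{On the derivation of homogeneous hydrostatic equations}, M2AN Math. Model. Numer. Anal. 33 (1999).
\bibitem{GGN} E. Grenier, Y. Guo and T. Nguyen, \emph{Spectral instability of general symmetric shear flows in a two-dimensional channel}, Adv. Math. 292 (2016); arXiv:1402.1395.
\bibitem{HR} D. Han-Kwan and F. Rousset, \emph{Quasineutral limit for Vlasov-Poisson with Penrose stable data}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
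\bibitem{LWZ} H. Li, Y. Wang and Z. Zhang, \emph{Neutral curves and traveling waves in plane Poiseuille flow}, arXiv:2607.21265.
\bibitem{Lin} C. C. Lin, \emph{The Theory of Hydrodynamic Stability}, Cambridge University Press, 1955.
\bibitem{MW} N. Masmoudi and T. K. Wong, \emph{On the $H^s$ theory of hydrostatic Euler equations}, Arch. Ration. Mech. Anal. 204 (2012).
\bibitem{PZZ} M. Paicu, P. Zhang and Z. Zhang, \emph{On the hydrostatic approximation of the Navier-Stokes equations in a thin strip}, arXiv:1904.04438.
\bibitem{Ren} M. Renardy, \emph{Ill-posedness of the hydrostatic Euler and Navier-Stokes equations}, Arch. Ration. Mech. Anal. 194 (2009).
\bibitem{Rom} V. A. Romanov, \emph{Stability of plane-parallel Couette flow}, Funct. Anal. Appl. 7 (1973).
\bibitem{WW} C. Wang and Y. Wang, \emph{Optimal Gevrey stability of hydrostatic approximation for the Navier-Stokes equations in a thin domain}, arXiv:2206.03873.
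\bibitem{WWZ} C. Wang, Y. Wang and Z. Zhang, \emph{Gevrey stability of hydrostatic approximate for the Navier-Stokes equations in a thin domain}, arXiv:2004.05537.
\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, \emph{Linear inviscid damping and vorticity depletion for shear flows}, Ann. PDE 5 (2019).
\end{thebibliography}
\end{document}
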